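\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ck}{^\vee}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dimv}{\operatorname{\mathbf{dim}}}
\newcommand{\bcl}{\overline{\operatorname{cl}}}
\newcommand{\bCone}{\overline{\operatorname{Cone}}}
\newcommand{\bF}{\overline{\mathcal{F}}}

\begin{document}
\title{Cambrian fans for all Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

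\begin{abstract}
Reading and Speyer proved that the $c$-Cambrian fan of a finite Coxeter group is combinatorially isomorphic to the $c$-cluster fan. We extend this theorem to every Coxeter group of finite rank and every real Cartan matrix, crystallographic or not and symmetrizable or not. The Cambrian cones are the part, meeting the Tits cone, of a simplicial fan whose maximal cones are indexed by all $c$-noncrossing partitions. An explicit piecewise linear map identifies this fan with the $c$-cluster fan. As applications, we determine which real acyclic exchange matrices have sign-coherent $\mathbf c$-vectors, and we prove that every dual Artin group is naturally isomorphic to the corresponding Artin group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}
A Coxeter element $c$ of a finite Coxeter group $W$ gives rise to three equinumerous families: the $c$-clusters of almost positive roots, the $c$-noncrossing partitions and the $c$-sortable elements \cite{FZ,R}. Two of these families come with a fan. The clusters span the maximal cones of the \emph{$c$-cluster fan}. The sortable elements index the maximal cones of the \emph{$c$-Cambrian fan}, which is obtained by erasing walls from the Coxeter arrangement. The main theorem of Reading and Speyer \cite[Theorem~1.1]{RS1} says that Reading's bijection $\cl_c$ from sortable elements to clusters induces a combinatorial isomorphism of these fans.

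For infinite $W$, each sortable element $v$ still has a Cambrian cone $\Cone_c(v)$. Reading and Speyer showed that these cones intersect properly inside the Tits cone, and conjectured that they form a fan \cite[Section~9]{RS2}. When the Cartan matrix is integral and symmetrizable, cluster algebras and hereditary algebras complete the picture. The Cambrian cones form a subfan of the $\mathbf g$-vector fan \cite{RS3}, clusters are described by rigid modules \cite{Hu,IT}, and the walls of the $\mathbf g$-vector cones are described in \cite{ST}. In affine type there is also an explicit model by roots \cite{RSt}. None of this applies to an infinite Coxeter group with a label other than $2,3,4,6,\infty$. For real exchange matrices, Akagi and Chen \cite{AC} construct the $\mathbf g$-vector fan under hypotheses that they verify in rank two, in the finite Coxeter types, and for rescalings of integer matrices; see also \cite{DT} and \cite[Section~4]{AY}.

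The goal of this paper is to prove the isomorphism with no hypothesis on the group or on the Cartan matrix. In infinite type there are too few sortable elements, and we replace them by the noncrossing partitions, that is, by the interval $[1,c]$ in the absolute order. Each $u\in[1,c]$ determines a reflection subgroup $W_u$. Let $\bCone_c(u)$ be the cone of linear functionals that are nonpositive on the simple roots of $W_u$ and nonnegative on the simple roots of $W_{cu^{-1}}$. Clusters are defined in Section~\ref{root sec}, and a set of roots $\bcl_c(u)$ is defined in \eqref{bcl}.

\begin{theorem}\label{main}
Let $W$ be a Coxeter group of finite rank $n$, let $A$ be any real Cartan matrix for $W$, and let $c$ be a Coxeter element.
\begin{enumerate}
\item[(i)] The $c$-clusters span the maximal cones of a simplicial fan, the $c$-cluster fan, whose combinatorial type does not depend on $A$. Every cluster has $n$ elements, every compatible set of $n-1$ elements lies in exactly two clusters, and the exchange graph is connected.
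\item[(ii)] The cones $\bCone_c(u)$, for $u\in[1,c]$, are the maximal cones of a simplicial fan $\bF_c$. The map $\bcl_c$ is a bijection from $[1,c]$ to the $c$-clusters, and it induces a combinatorial isomorphism from $\bF_c$ to the $c$-cluster fan.
\item[(iii)] The Cambrian cones are exactly the maximal cones of $\bF_c$ that meet the interior of the Tits cone. The isomorphism takes $\Cone_c(v)$ to the cone spanned by $\cl_c(v)$.
\end{enumerate}
\end{theorem}

For finite $W$ this is \cite[Theorem~1.1]{RS1}. Part (iii) proves the conjecture of \cite{RS2} for all Cartan matrices. We call $\bF_c$ the \emph{completed Cambrian fan}, although it need not cover the whole space.

Theorem~\ref{main} answers, for acyclic matrices, the question of Akagi and Chen of which real exchange matrices are sign-coherent. Call a real matrix $B$ with zero diagonal \emph{acyclic} if, after reindexing, for all $i<j$ either $b_{ij}>0>b_{ji}$ or $b_{ij}=b_{ji}=0$.

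\begin{theorem}\label{sign}
All $\mathbf c$-vectors of a real acyclic matrix $B$ are sign-coherent if and only if each number $-b_{ij}b_{ji}$ with $i\ne j$ lies in $\{4\cos^2(\pi/m):m=2,3,\dots\}\cup[4,\infty)$. In that case the cones dual to the $C$-matrices are exactly the maximal cones of a completed Cambrian fan.
\end{theorem}

The structure of the map $\bcl_c$ also has a consequence for Artin groups. The interval $[1,c]$ defines the \emph{dual Artin group}, a quotient of the Artin group of $W$, and the two groups have been conjectured to be isomorphic. This is known in finite type \cite{Be}, in affine type \cite{MS}, for free groups \cite{Be2}, in rank three \cite{DPS} and in extra-large type \cite{OB}; see \cite{Go} for a recent survey. We reduce the general case to rank three.

\begin{theorem}\label{artin}
For every Coxeter group of finite rank and every Coxeter element, the natural map from the Artin group to the dual Artin group is an isomorphism.
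\end{theorem}

Our method is to unfold $A$ to a weighted quiver, infinite in general, so that each reflection in $[1,c]$ becomes a block of exceptional modules. Unfolding goes back, for Coxeter groups, to Lusztig and M\"uhlherr \cite{Mu}. Weighted and infinite unfoldings of exchange matrices appear in \cite{DT} and \cite{HL}. The key point here is that $\Hom$ and $\Ext$ are never both present between two blocks of a factorization (Lemma~\ref{uniform}). This lets us carry arguments of Ringel \cite{Ri2} and of Derksen and Weyman \cite{DW}, and a theorem of Buan, Reiten, Speyer and Thomas \cite{BRT,ST}, from modules to blocks. One intermediate result, that $u$ is a Coxeter element of $W_u$, is a recent theorem of Wegener \cite{We}. We include a proof, and claim no novelty for that result or its method.

Sections~\ref{root sec} and~\ref{unfold sec} contain the definitions and the unfolding. Sections~\ref{nc sec} and~\ref{cluster sec} treat the combinatorics, and Section~\ref{proof sec} proves Theorem~\ref{main}. The last two sections prove Theorems~\ref{sign} and~\ref{artin}.

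\section{Roots and the absolute order}\label{root sec}
In this section we fix notation and define clusters. Let $(W,S)$ be a Coxeter system with $S=\{s_1,\dots,s_n\}$, labels $m_{ij}$, length function $\ell$ and set of reflections $T$. Let $c=s_1\cdots s_n$. For $I\subseteq\{1,\dots,n\}$, let $c_I$ be the subword of $c$ with letters indexed by $I$, and let $\br{j}$ be the complement of $\{j\}$.

A \emph{Cartan matrix} for $W$ is a real matrix $A$ with $a_{ii}=2$ such that, for $i\ne j$, we have $a_{ij}\le0$, $a_{ij}=0$ if and only if $a_{ji}=0$, and $a_{ij}a_{ji}=4\cos^2(\pi/m_{ij})$. When $m_{ij}=\infty$, the last condition is relaxed to $a_{ij}a_{ji}\ge4$. The \emph{standard} Cartan matrix has $a_{ij}=-2\cos(\pi/m_{ij})$.

Let $V$ and $V\ck$ be real vector spaces with bases $(\alpha_i)$ and $(\alpha_i\ck)$, paired by $K(\alpha_i\ck,\alpha_j)=a_{ij}$. The group $W$ acts by $s_ix=x-K(\alpha_i\ck,x)\alpha_i$ on $V$ and by $s_iy=y-K(y,\alpha_i)\alpha_i\ck$ on $V\ck$, and it preserves $K$. For the standard matrix we identify $V\ck$ with $V$. A \emph{root} $\gamma=w\alpha_i$ has coroot $\gamma\ck=w\alpha_i\ck$ and reflection $t_\gamma=ws_iw^{-1}$. Every root is positive or negative. A reflection $t$ has a positive root $\beta_t$, unique up to a positive scalar, and we ignore such scalars when only rays matter. The root $w\beta_t$ is negative if and only if $\ell(wt)<\ell(w)$. (See \cite[Chapter~4]{BB}.) Thus signs of roots do not depend on $A$.

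We use the following results of Dyer \cite{Dy}. A reflection subgroup $W'$ is a Coxeter group with respect to its \emph{canonical generators}. These are the reflections $t\in W'$ that send no positive root of $W'$, other than $\beta_t$, to a negative root. For $w\in W'$ and $t\in T\cap W'$, the inequality $\ell(wt)<\ell(w)$ holds in $W$ if and only if it holds in $W'$. A set of reflections is the set of canonical generators of the group it generates if and only if each of its pairs is. We call such a pair a \emph{canonical pair}.

A \emph{factorization} of $u\in W$ is a shortest expression of $u$ as a product of reflections, and its length is the \emph{rank} of $u$. The \emph{absolute order} has $u\le v$ if some factorization of $v$ contains a factorization of $u$ as a subword, or equivalently as a prefix or as a suffix. The symbol $\le$ on $W$ always denotes this order. A \emph{Hurwitz move} replaces adjacent letters $(t,t')$ by $(tt't,t)$, or does the reverse. The element $c$ has rank $n$, and all of its factorizations are Hurwitz equivalent \cite{IS,BDSW}. In particular, the roots of a factorization of $c$ form a basis of $V$.

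The \emph{Euler form} $E$ on $V\ck\times V$ is given by $E(\alpha_i\ck,\alpha_j)=a_{ij}$, $1$ or $0$ according as $i<j$, $i=j$ or $i>j$. Put $\pi_j=s_n\cdots s_{j+1}\alpha_j$. These are the positive roots that $c$ makes negative. The coefficient of $\alpha_j$ in $\pi_j$ is $1$, and $c\,t_{\pi_j}=c_{\br j}$.

The \emph{almost positive $c$-roots} are the $-\alpha_j$ and the $\beta_t$ for reflections $t\le c$. The root $-\alpha_j$ is \emph{compatible} with $\beta$ if $\alpha_j$ has coefficient zero in $\beta$. Distinct roots $\beta_t$ and $\beta_{t'}$ are \emph{compatible} if
\[K(\beta_t\ck,\beta_{t'})\ge0\quad\text{and one of $tt'$, $t't$ lies in }[1,c].\]
This follows Brady and Watt's description of compatibility in finite type \cite{BW}. Lemmas~\ref{uniform} and~\ref{dihedral} will show that the relation is symmetric and independent of $A$. A \emph{$c$-cluster} is a maximal set of pairwise compatible almost positive $c$-roots. Two clusters are adjacent in the \emph{exchange graph} if they differ in one element.

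\section{Unfoldings}\label{unfold sec}
In this section we attach a family of quiver representations to each reflection $t\le c$. An \emph{unfolding} of $A$ is a quiver $Q$ of bounded degree, together with a partition of its vertices into nonempty \emph{colors} $Q_1,\dots,Q_n$ and a positive weight $w_x$ for each vertex $x$. Every arrow must go from some $Q_i$ to some $Q_j$ with $i<j$. Writing $n_{xy}$ for the number of arrows between $x$ and $y$, we require
\begin{equation}\label{weights}
\sum_{x\in Q_i}n_{xy}w_x=-a_{ij}w_y\qquad(i\ne j,\ y\in Q_j).
\end{equation}

\begin{lemma}\label{exists}
Every Cartan matrix has an unfolding. The standard Cartan matrix has a finite unfolding in which $\sum_{x\in Q_i}w_x^2$ is independent of $i$.
\end{lemma}
\begin{proof}
Let $x_1$ have color $i$ and weight $w_1>0$, and let $j\ne i$. Put $w_0=0$ and $w_{k+1}=-aw_k-w_{k-1}$, where $a=a_{ji}$ for odd $k$ and $a=a_{ij}$ for even $k$. Up to a positive factor depending on the parity of $k$, the number $w_k$ is $\sin(k\pi/m_{ij})$ if $m_{ij}<\infty$, and is $k$ or $\sinh(k\varphi)$ with $\varphi>0$ otherwise. So the path on vertices $x_k$, for $1\le k<m_{ij}$, with alternating colors $i,j$ and weights $w_k$, satisfies \eqref{weights} for these two colors. Start with one vertex of each color. Whenever a vertex of color $i$ does not yet lie on such a path for $\{i,j\}$, attach a new one starting at that vertex. Iterating gives a forest with degrees at most $2(n-1)$, which we orient by the colors.

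For the standard matrix, let $\Lambda=\prod_e\{1,\dots,m_e-1\}$, over the pairs $e=\{i,j\}$ with $m_e<\infty$. Put $Q_i=\{i\}\times\Lambda$ and give $(i,k)$ the weight $\prod_e\sin(k_e\pi/m_e)$. If $m_{ij}<\infty$, join $(i,k)$ to $(j,k')$ when $k'$ is obtained from $k$ by changing the coordinate $\{i,j\}$ by $\pm1$. If $m_{ij}=\infty$, join $(i,k)$ to $(j,k)$ twice.
\end{proof}

We call the second construction the \emph{standard unfolding}. Until further notice, $A$ and $Q$ are arbitrary.

Let $(e_x)$ be the simple roots of $Q$. Let $\br{\cdot,\cdot}$ be the Euler form of $Q$, so that $\br{e_x,e_y}$ is $\delta_{xy}$ minus the number of arrows $x\to y$, and let $(d,e)=\br{d,e}+\br{e,d}$. These are defined when at least one argument has finite support. Define linear maps by $p(e_x)=w_x\alpha_i$ for $x\in Q_i$, and $\sigma(\alpha_i\ck)=\sum_{x\in Q_i}w_xe_x$. By \eqref{weights},
\begin{equation}\label{adjoint}
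\br{\sigma y,d}=E(y,pd),\qquad(\sigma y,d)=K(y,pd).
\end{equation}
Let $\tilde s_i$ be the product of the commuting simple reflections of $Q$ of color $i$. It follows from \eqref{adjoint} that $p\tilde s_i=s_ip$ and $\sigma s_i=\tilde s_i\sigma$.

A \emph{lift} of a root $\gamma$ is a real root $g$ of $Q$ with $p(g)=w_g\gamma$ for some $w_g>0$. Real roots are positive or negative and have connected support, so the lifts of $\alpha_i$ are the $e_x$ with $x\in Q_i$. Hence, if $\gamma=z\alpha_i$ and $\tilde z$ is a corresponding word in the $\tilde s_j$, the lifts of $\gamma$ are the $\tilde ze_x$ with $x\in Q_i$. They are pairwise orthogonal, they have the sign of $\gamma$, their total dimensions are bounded, and each vertex lies in the support of only finitely many of them. Moreover
\begin{equation}\label{sum}
\sigma(\gamma\ck)=\sum_g w_g\,g,
\end{equation}
summed over the lifts of $\gamma$. For $t=t_\gamma$, the product $\tilde t$ of the reflections in these lifts is $\tilde z\tilde s_i\tilde z^{-1}$. It takes the lifts of any root $\gamma'$ to the lifts of $t\gamma'$.

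By a \emph{module} we mean a complex representation of $Q$ of finite total dimension, and $\Ext$ means $\Ext^1$. Finitely many modules live on a finite subquiver, so the usual theory applies \cite{CB}. We have $\br{\dimv X,\dimv Y}=\dim\Hom(X,Y)-\dim\Ext(X,Y)$. The functor $\Ext(-,Z)$ takes injections to surjections, and $\Ext(Z,-)$ preserves surjections. A module $X$ is \emph{rigid} if $\Ext(X,X)=0$, and \emph{exceptional} if it is also indecomposable. An exceptional module has only scalar endomorphisms and is determined by its dimension vector. We will often use the lemma of Happel and Ringel \cite[Lemma~4.1]{HR}: if $X$ and $Y$ are indecomposable and $\Ext(Y,X)=0$, then every nonzero map $X\to Y$ is injective or surjective. In particular:
\begin{equation}\label{no epi mono}
\parbox{0.82\textwidth}{If $X$ and $Z$ are indecomposable and $\Ext(Z,X)=0$, then a proper surjection $X\to Y\neq0$ cannot be followed by a proper injection $Y\to Z$.}
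\end{equation}

\begin{lemma}\label{blocks}
Let $t_1\cdots t_n$ be a factorization of $c$. The lifts of $\beta_{t_i}$ are the dimension vectors of a set $\X(t_i)$ of exceptional modules. If $X\in\X(t_i)$ and $Y\in\X(t_j)$ are distinct and $i\le j$, then $\Hom(Y,X)=\Ext(Y,X)=0$.
\end{lemma}
\begin{proof}
For $s_1\cdots s_n$ take the simple modules. It remains to check that the statement survives a Hurwitz move at adjacent letters $(t,t')$. For $Y\in\X(t')$, let $LY$ be the cone, in the derived category, of the evaluation map
\[\textstyle\bigoplus_{X\in\X(t)}\operatorname{RHom}(X,Y)\otimes X\to Y.\]
Only finitely many summands are nonzero. This is the usual left mutation. It is fully faithful on the objects $Y$ with $\operatorname{RHom}(Y,X)=0$ for all $X\in\X(t)$, and it satisfies $\operatorname{RHom}(X,LY)=0$. So the $LY$ are pairwise orthogonal exceptional objects, and each is a shifted module because the category is hereditary. The class of $LY$ is $\tilde t\dimv Y$, so these modules form $\X(tt't)$. The required vanishing with the other letters passes to cones. The reverse move uses the dual construction $RX$.
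\end{proof}

We call $\X(t)$ the \emph{block} of $t$, and its elements the \emph{members} of the block. For a finite unfolding, the members of the blocks of a factorization of $c$ form a complete exceptional sequence, so their dimension vectors form a basis. By \eqref{adjoint} and \eqref{sum}, every factorization of $c$ satisfies
\begin{equation}\label{triangular}
E(\beta_{t_i}\ck,\beta_{t_j})=K(\beta_{t_i}\ck,\beta_{t_j}),\ 1\text{ or }0\quad\text{according as }i<j,\ i=j\text{ or }i>j.
\end{equation}
The mutations in the proof come with exact sequences
\begin{gather}
0\to H^{-1}LY\to\bigoplus_X\Hom(X,Y)\otimes X\to Y\to H^0LY\to\bigoplus_X\Ext(X,Y)\otimes X\to0,\label{L}\\
0\to\bigoplus_Y\Ext(X,Y)^*\otimes Y\to H^0RX\to X\to\bigoplus_Y\Hom(X,Y)^*\otimes Y\to H^1RX\to0.\label{R}
\end{gather}

\begin{lemma}\label{uniform}
Let $t\ne t'$ be reflections with $tt'\le c$, and let $\kappa=K(\beta_t\ck,\beta_{t'})$. Then $K(\beta_{t'}\ck,\beta_t)$ has the same sign as $\kappa$. For $X\in\X(t)$ and $Y\in\X(t')$, we have $\Hom(X,Y)=0$ unless $\kappa>0$, and $\Ext(X,Y)=0$ unless $\kappa<0$. If $\kappa\ne0$, then every member of either block belongs to a pair $(X,Y)$ for which $\Hom(X,Y)$ or $\Ext(X,Y)$ is nonzero.
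\end{lemma}
\begin{proof}
Suppose that $\Ext(X',Y')\ne0$ for one pair of members. By \eqref{L}, $LY'$ lies in degree $0$, so its class is positive. The classes of all the $LY$ are lifts of the single root $t\beta_{t'}$, so they are all positive. Therefore $H^{-1}LY=0$ for all $Y$, and every nonzero map from a member of $\X(t)$ to a member of $\X(t')$ is injective. The same argument with \eqref{R} shows that every such map is surjective. No such map is an isomorphism, by Lemma~\ref{blocks}, so there are none.

Thus $\Hom$ and $\Ext$ do not both occur, and the numbers $(\dimv X,\dimv Y)$ are all nonnegative or all nonpositive. The lemma now follows from two instances of \eqref{adjoint}, in which we write $w_X$ for $w_{\dimv X}$:
\[\sum_Xw_X(\dimv X,\dimv Y)=w_Y\kappa,\qquad\sum_Yw_Y(\dimv Y,\dimv X)=w_XK(\beta_{t'}\ck,\beta_t).\qedhere\]
\end{proof}

A factorization $r_1\cdots r_k$ of an element of $[1,c]$ is \emph{simple} if $K(\beta_{r_i}\ck,\beta_{r_j})\le0$ for all $i\ne j$. The \emph{size} $|t|$ of a reflection $t\le c$ is the sum of the dimensions of the members of $\X(t)$ in the standard unfolding. It is a positive integer.

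\begin{lemma}\label{size}
Let $t$ be a letter of a factorization that is Hurwitz equivalent to a simple factorization $r_1\cdots r_k$. Then $\beta_t=\sum x_i\beta_{r_i}$ with all $x_i\ge0$. For the standard Cartan matrix, $|t|\ge\sum_{x_i>0}|r_i|$.
\end{lemma}
\begin{proof}
By Lemma~\ref{uniform}, there are no maps between distinct members of the blocks $\X(r_i)$. So the modules filtered by these members form a subcategory closed under kernels, cokernels and extensions, and the members are its simple objects \cite{Ri1}. By \eqref{L} and \eqref{R}, this subcategory contains $\X(t)$. Applying $p$ gives the first claim. In the standard unfolding, compare the two sides of $\sigma\beta_t=\sum x_i\sigma\beta_{r_i}$ using \eqref{sum}. If $x_i>0$, then every member of $\X(r_i)$ is a composition factor, in this subcategory, of some member of $\X(t)$. This gives the second claim.
\end{proof}

\begin{lemma}\label{dihedral}
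Let $t\ne t'$ be reflections with $tt'\le c$. Then $K(\beta_t\ck,\beta_{t'})$ is zero if $t$ and $t'$ commute, negative if they form a noncommuting canonical pair, and positive otherwise. The pair $(t,t')$ is Hurwitz equivalent to a canonical pair. If it is not itself canonical, then $|t|+|t'|$ exceeds the sum of the sizes of that pair.
\end{lemma}
\begin{proof}
The claim about commuting reflections follows from the first assertion of Lemma~\ref{uniform} and the independence of the two roots. Every reflection of $W'=\br{t,t'}$ occurs in the Hurwitz orbit of $(t,t')$. So if $K(\beta_t\ck,\beta_{t'})\le0$, then by Lemma~\ref{size} every positive root of $W'$ is a nonnegative combination of $\beta_t$ and $\beta_{t'}$. Since $t$ preserves the coefficient of $\beta_{t'}$, it is a canonical generator, and likewise so is $t'$.

Now let $r$ be a canonical generator of $W'$. The orbit contains pairs $(r,x)$ and $(rxr,r)$. The root $r\beta_x$ is positive and $K(\beta_r\ck,r\beta_x)=-K(\beta_r\ck,\beta_x)$. So one of these two pairs has $K\le0$ and is canonical. If $(t,t')$ is canonical and $K(\beta_t\ck,\beta_{t'})>0$, this argument with $(r,x)=(t,t')$ shows that $(tt't,t)$ is canonical too. That forces $tt't=t'$, a contradiction. The last claim follows from Lemma~\ref{size}, since a noncanonical reflection of $W'$ has both coefficients positive.
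\end{proof}

In particular, the sign of $K$ on two letters of a factorization of $c$ does not depend on $A$. The last lemma of this section is the source of the fan property. A \emph{rigid weighting} is a positive real function $\mu$ on a set $\mathcal M$ of nonisomorphic indecomposable modules with the following properties: $\Ext(X,Y)=0$ for all $X,Y\in\mathcal M$, the dimensions are bounded, and each vertex is in the support of only finitely many of the modules. Put $\dimv\mu=\sum\mu(X)\dimv X$. For finite quivers, the next statement is well known.

\begin{lemma}\label{unique}
A rigid weighting $\mu$ is determined by $\dimv\mu$.
\end{lemma}
\begin{proof}
For a module $N$, let $h_\mu(N)=\sum\mu(X)\dim\Hom(X,N)$. Every submodule $N'\subseteq N$ has $\br{\dimv\mu,\dimv N'}\le h_\mu(N')\le h_\mu(N)$. Equality holds when $N'$ is the sum of the images of all maps from $\mathcal M$ to $N$, because this $N'$ is a quotient of a finite sum of modules in $\mathcal M$ and so $\Ext(X,N')=0$ for $X\in\mathcal M$. Thus $\dimv\mu$ determines $h_\mu$, and hence also $\sum\mu(X)\dim\Ext(X,N)$.

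If $\dimv\mu'=\dimv\mu$, it follows that $\Ext$ vanishes on $\mathcal M\cup\mathcal M'$. By \eqref{no epi mono}, a chain of nonzero nonisomorphisms in this set consists of injections followed by surjections, so the lengths of such chains are bounded. Extend $\mu$ and $\mu'$ by zero. If they differ, we can choose $N$ at which they differ and which receives no nonzero map from any other such module. Then $h_\mu(N)-h_{\mu'}(N)=\mu(N)-\mu'(N)\ne0$, a contradiction.
\end{proof}

\section{Noncrossing partitions}\label{nc sec}
In this section we attach a cone and a set of roots to each $u\in[1,c]$. We begin with Wegener's theorem \cite{We}, in the form we need. The proof adapts that of Ringel \cite{Ri2}.

\begin{prop}\label{prefix}
Let $u\le c$. Every factorization of $u$ is Hurwitz equivalent to a simple one, and the simple factorization is unique up to commutations. Its letters are the canonical generators of the group $W_u$ that they generate.
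\end{prop}
\begin{proof}
By Lemma~\ref{dihedral} we may use the standard unfolding. In a given Hurwitz orbit, choose $r_1\cdots r_k$ with least total size. Suppose that $K(\beta_{r_i},\beta_{r_j})>0$ for some $i<j$, with $j-i$ minimal. There is a nonzero map $X\to Y$ from a member of $\X(r_i)$ to a member of $\X(r_j)$, and it is injective or surjective. Let $Z\in\X(r_l)$ with $i<l<j$. In the injective case, $\Ext(Y,Z)=0$ implies $\Ext(X,Z)=0$. By Lemma~\ref{uniform} and minimality, $r_i$ then commutes with every such $r_l$. In the surjective case, $\Ext(Z,X)=0$ implies $\Ext(Z,Y)=0$, and $r_j$ commutes with every such $r_l$. So we may assume $j=i+1$. Lemma~\ref{dihedral} then lowers the total size, a contradiction. Hence $r_1\cdots r_k$ is simple, and its letters are pairwise canonical.

For uniqueness, complete two simple factorizations of $u$ by the same factorization of $u^{-1}c$. The members of the blocks of either one generate the category perpendicular to the members of the remaining blocks \cite{CB}. As in Lemma~\ref{size}, they are the simple objects of that category. So the two factorizations have the same letters. By \eqref{triangular}, noncommuting letters occur in the same order.
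\end{proof}

Thus $u$ is a Coxeter element of $W_u$, and the interval $[1,u]$ is the same in $W_u$ as in $W$. We call the $\beta_{r_i}$ the \emph{simple roots} of $u$ and write $V_u$ for their span. Signs of roots, and signs of $K$ on letters of a factorization of $u$, are the same in $W_u$ as in $W$. So we may apply combinatorial results about $(W,c)$ to $(W_u,u)$.

A \emph{$c$-frame} is a sequence of roots $(\gamma_1,\dots,\gamma_n)$, taken up to commutations, such that
\begin{enumerate}
\item[(i)] the reflections $t_i=t_{\gamma_i}$ satisfy $t_1\cdots t_n=c$;
\item[(ii)] the positive roots precede the negative roots; and
\item[(iii)] $K(\gamma_i\ck,\gamma_j)\le0$ whenever $i\neq j$ and $\gamma_i$, $\gamma_j$ have the same sign.
\end{enumerate}
These are the conditions of Speyer and Thomas \cite[Theorem~1.4]{ST}. By Proposition~\ref{prefix}, frames are in bijection with $[1,c]$. The frame of $u$ consists of the simple roots of $cu^{-1}$ followed by the negatives of the simple roots of $u$, and
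\[\bCone_c(u)=\{\theta\in V^*:\theta(\gamma_i)\ge0\text{ for all }i\}.\]
The following definition extends one given in finite type by Biane and Josuat-Verg\`es \cite{BJV}:
\begin{equation}\label{bcl}
\bcl_c(u)=\{\beta_\tau:\tau\in T,\ u\tau\le c,\ \ell(u\tau)<\ell(u)\}\cup\{-\alpha_j:u\le c_{\br j}\}.
\end{equation}

\begin{example}
Let $n=2$ and $m_{12}=\infty$. For $u=1$, $s_1$, $s_1s_2s_1$ and $c$, the sets $\bcl_c(u)$ are $\{-\alpha_1,-\alpha_2\}$, $\{\alpha_1,-\alpha_2\}$, $\{\alpha_1,s_1\alpha_2\}$ and $\{\alpha_2,s_2\alpha_1\}$. The first three are $\cl_c(v)$ for $v=1$, $s_1$ and $s_1s_2$. The fourth does not come from a sortable element, and its cone is the negative of the dominant chamber.
\end{example}

For any roots satisfying (i), put $\lambda_i=-t_n\cdots t_{i+1}\gamma_i$. The reflections of $\lambda_n,\dots,\lambda_1$ form a factorization of $c$, and this sequence of roots determines the $\gamma_i$.

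\begin{lemma}\label{dual}
We have $E(\lambda_i\ck,\gamma_j)=-\delta_{ij}$. For the frame of $u$, each $\lambda_i$ is positive or is some $-\pi_j$. Replacing each $-\pi_j$ by $-\alpha_j$ turns $\{\lambda_1,\dots,\lambda_n\}$ into $\bcl_c(u)$.
\end{lemma}
\begin{proof}
Moving $t_i$ to the end by Hurwitz moves gives a factorization consisting of the other $t_j$ followed by $t_{\lambda_i}$. Also $\gamma_i+\lambda_i$ lies in the span of the other $\gamma_j$. So \eqref{triangular} gives the first claim.

Let $u'=cu^{-1}=t_1\cdots t_k$ and $u=t_{k+1}\cdots t_n$. Since $u$ is a Coxeter element of $W_u$, the $\lambda_i$ with $i>k$ are the positive roots of $W_u$ that $u$ makes negative. These are the $\beta_\tau$ in \eqref{bcl} for which $u\tau$ is a lower cover of $u$.

The upper covers of $u$ in $[1,c]$ are the elements $v=t_\rho u$ with $\rho$ positive and $t_\rho\le u'$. Put $\delta=u^{-1}\rho$, so that $v=ut_\delta$ and $c\delta=u'\rho$. We have $\ell(v)<\ell(u)$ if and only if $\delta$ is negative. Also $c\delta$ is negative if and only if $\rho=t_k\cdots t_{i+1}\gamma_i$ for some $i\le k$, that is, if and only if $\delta=-\lambda_i$ for some $i\le k$. So we must compare the signs of $\delta$ and $c\delta$. They agree unless $\delta=\pm\pi_j$ for some $j$.

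Now $ut_{\pi_j}$ is an upper cover of $u$ in $[1,c]$ if and only if $u\le ct_{\pi_j}=c_{\br j}$. In that case $u$ lies in the subgroup generated by $S\setminus\{s_j\}$. So $\alpha_j$ has coefficient $1$ in $u\pi_j$, and $\delta=+\pi_j$. Therefore the $\lambda_i$ with $i\le k$ are the roots $-\delta$ for the upper covers with $\delta$ negative, together with the $-\pi_j$ for which $u\le c_{\br j}$.
\end{proof}

Call an upper cover $v$ of $u$ in $[1,c]$ \emph{short} if $\ell(v)<\ell(u)$. For a reflection $t$ below an element $x$ of rank two, $x$ is a short cover of $t$ exactly when $t$ is not a canonical generator of $W_x$. The next lemma is a form of Schofield induction \cite{Sch}.

\begin{lemma}\label{short}
Use the standard Cartan matrix, and let $u\le c$.
\begin{enumerate}
\item[(i)] If $u$ is not of the form $c_I$, then $u$ has a short cover.
\item[(ii)] If $v$ is a short cover of $u$, then each simple root of $v$ has positive coefficient in some simple root of $u$.
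\item[(iii)] Distinct short covers $v_1,v_2$ of $u$ have a common upper cover $y\le c$, and $V_y=V_{v_1}+V_{v_2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), choose $I$ minimal with $u\le c_I$. The set $\bcl_{c_I}(u)$ has $|I|$ elements, all positive. The number that come from lower covers is the rank of $u$, which is less than $|I|$.

For (ii), write $u=v\tau$, and suppose that $V_u$ is spanned by all the simple roots of $v$ but the $j$th. By \eqref{triangular}, $E(\beta_\tau,V_u)=0$. The form $E$ is nondegenerate on $V_v$, so by Lemma~\ref{dual} the root $\beta_\tau$ is the root $\pi_j$ of $(W_v,v)$. Hence $\ell(v\tau)<\ell(v)$, a contradiction.

For (iii), the proof of Lemma~\ref{dual} shows that $cv_1^{-1}$ and $cv_2^{-1}$ are obtained by deleting two different letters from the simple factorization of $cu^{-1}$. Define $y$ so that $cy^{-1}$ is obtained by deleting both. Then $y$ covers $v_1$ and $v_2$. The spaces $V_{v_1}$ and $V_{v_2}$ are distinct, because each is spanned by $V_u$ and a different one of the independent roots $\lambda_i$.
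\end{proof}

\section{The cluster complex}\label{cluster sec}
In this section we show that the clusters are the sets $\bcl_c(u)$, and we describe their exchanges. The statements are independent of $A$, so in the proofs we use the standard unfolding. The first proof adapts the algorithm of Derksen and Weyman \cite{DW}.

\begin{prop}\label{flag}
Let $F$ be a set of reflections in $[1,c]$ whose roots are pairwise compatible and lie in the span of $\{\alpha_i:i\in I\}$. Then $F$ can be ordered to form a factorization of an element of $[1,c_I]$.
\end{prop}
\begin{proof}
By Lemmas~\ref{blocks} and~\ref{uniform}, the direct sum $M$ of the members of the blocks of $F$ is rigid. The weights $\mu(X)=w_X$ form a rigid weighting with $\dimv\mu=\sigma\xi$, where $\xi=\sum_{t\in F}\beta_t$. Call a factorization $r_1\cdots r_m$ of an element of $[1,c_I]$ \emph{filtering} if each of these members $X$ has a filtration $X=X^0\supseteq\dots\supseteq X^m=0$ in which $X^{i-1}/X^i$ is a direct sum of members of $\X(r_i)$. The simple factorization of $c_I$ is filtering.

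Complete a filtering factorization to a factorization of $c$, and expand $\xi$ in its roots, with coefficients $\xi_i$. The dimension vectors of all the members of its blocks form a basis, so
\[\sum_Xw_X\dimv(X^{i-1}/X^i)=\xi_i\,\sigma\beta_{r_i}.\]
Take $m$ minimal. Then all $\xi_i>0$ for $i\le m$, every member of $\X(r_i)$ occurs in some $X^{i-1}/X^i$, and $\sum|r_i|\le\dim M$. Among filtering factorizations of this length, take one with $\sum|r_i|$ maximal. If $K(\beta_{r_i},\beta_{r_j})\ge0$ for all $i,j$, then Lemma~\ref{unique} gives $F=\{r_1,\dots,r_m\}$ and we are done. Otherwise choose $i<j$ with $K(\beta_{r_i},\beta_{r_j})<0$ and $j-i$ minimal.

We claim that there is no chain $i=l_0<l_1<\dots<l_q=j$ in which consecutive letters have $K>0$. Such a chain has $q\ge2$, and Lemma~\ref{uniform} provides nonzero maps $Y_0\to\dots\to Y_q$ between members of the corresponding blocks. Some $Z\in\X(r_j)$ has $\Ext(Y_0,Z)\ne0$, while $\Ext(Y_1,Z)=0$. So the first map is not injective. Dually, the last map is not surjective. Then some proper surjection is followed by a proper injection, contrary to \eqref{no epi mono}. This proves the claim.

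By the claim, commutations can move the intermediate letters that are reachable from $r_i$ by such chains to the right of $r_j$, and the others to the left of $r_i$. There are no extensions between the blocks of commuting letters, so the factorization remains filtering. Thus we may assume $j=i+1$.

We next show that $N=\bigoplus_XX^{i-1}/X^{i+1}$ is rigid. Suppose that $P$ is rigid, $P'\subseteq P$ and $\Hom(P',P/P')=0$. Then $\Ext(P',P)=\Ext(P,P/P')=0$, and the long exact sequences show that $P'$ and $P/P'$ are rigid. By Lemma~\ref{blocks}, this applies first to $\bigoplus X^{i-1}\subseteq M$ and then to $\bigoplus X^{i+1}\subseteq\bigoplus X^{i-1}$. So $N$ is rigid.

The summands of $N$ inherit a rigid weighting with dimension vector $\sigma\zeta$, where $\zeta=\xi_i\beta_{r_i}+\xi_{i+1}\beta_{r_{i+1}}$. Rigidity gives $0<\br{\sigma\zeta,\sigma\zeta}=E(\zeta,p\sigma\zeta)$. By Lemma~\ref{exists}, $p\sigma$ is a positive scalar, so $K(\zeta,\zeta)>0$. In a dihedral root system, a nonnegative combination $\zeta$ of the simple roots with $K(\zeta,\zeta)>0$ lies in the cone spanned by two consecutive positive roots. Their reflections give a factorization $rr'=r_ir_{i+1}$ with $K(\beta_r,\beta_{r'})>0$. By Lemma~\ref{unique}, $N$ is a direct sum of members of $\X(r)$ and $\X(r')$. So replacing $(r_i,r_{i+1})$ by $(r,r')$ gives a filtering factorization. By Lemma~\ref{dihedral} its total size is larger, a contradiction.
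\end{proof}

We now quote the result on finite quivers that we need. It restates \cite[Theorems~1.1 and~1.4]{ST} together with the bijection of Buan, Reiten and Thomas \cite{BRT} recalled in \cite[Section~4.3]{ST}. Put $\tilde\omega(d,e)=\br{e,d}-\br{d,e}$ and $[a]_+=\max(a,0)$.

\begin{theorem}\label{ST}
Let $(X_1,\dots,X_N)$ be a complete exceptional sequence of a finite acyclic quiver. Choose signs $\epsilon_i$, and let $g_i=\epsilon_i\dimv X_i$, with reflection $r_i$. The following are equivalent.
\begin{enumerate}
\item[(a)] For $i<j$, we have $(g_i,g_j)\le0$ if $\epsilon_i=\epsilon_j$, and $(g_i,g_j)=0$ if $\epsilon_i<\epsilon_j$.
\item[(b)] The vectors $-r_N\cdots r_{i+1}g_i$ are the dimension vectors of the indecomposable summands of a rigid module $M$, together with the negatives of those of a projective module $P$ with $\Hom(P,M)=0$.
\end{enumerate}
The sets $\{g_i\}$ that arise in this way are exactly the sets of $\mathbf c$-vectors of the seeds of the quiver. Thus they are preserved by the mutation that replaces $g_k$ by $-g_k$ and each other $g_j$ by $g_j+[\epsilon_k\tilde\omega(g_k,g_j)]_+g_k$.
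\end{theorem}

Suppose that the reflections of the roots $\gamma_1,\dots,\gamma_n$ multiply to $c$, and list the lifts of these roots block by block. By Lemma~\ref{uniform}, condition (a) holds for this list if and only if the $\gamma_i$ can be commuted into a frame. The vectors in (b) are the lifts of the $\lambda_i$.

\begin{prop}\label{clusters}
The map $\bcl_c$ is a bijection from $[1,c]$ to the set of $c$-clusters.
\end{prop}
\begin{proof}
Apply (a)$\Rightarrow$(b) to the frame of $u$. The members of the blocks of the positive $\lambda_i$ are summands of the rigid module $M$, and their reflections occur in one factorization of $c$. So these roots are pairwise compatible. The lifts of $\pi_j$ are the dimension vectors of the projectives at the vertices of color $j$. So if $-\pi_j$ is one of the $\lambda_i$, then $M$ vanishes at these vertices, and $-\alpha_j$ is compatible with the positive $\lambda_i$. Thus $\bcl_c(u)$ is a compatible set of $n$ roots. By Lemma~\ref{dual} it determines the frame, and hence $u$.

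It remains to show that every compatible set is contained in some $\bcl_c(u)$. First suppose that it consists of the positive roots of a factorization of $c$. These are the roots $\lambda_n,\dots,\lambda_1$ for some sequence $(\gamma_i)$. Condition (b) holds with $P=0$, so the $\gamma_i$ form a frame, as required.

In general, let the set consist of the $\beta_t$ for $t\in F$ and the $-\alpha_j$ for $j\notin I$. By Proposition~\ref{flag}, $F$ forms a factorization of some $f\le c_I$. The first case, applied to $(W_f,f)$, gives $u\le f$ such that $ut\le f$ and $\ell(ut)<\ell(u)$ for all $t\in F$. Also $u\le c_{\br j}$ for $j\notin I$. So $\bcl_c(u)$ contains the given set.
\end{proof}

For an arbitrary Cartan matrix, let $\omega=K-2E$. Given a frame, let $\epsilon_k$ be the sign of $\gamma_k$, and put $b_{ij}=\omega(\gamma_i\ck,\gamma_j)$. By \eqref{triangular}, $b_{ij}$ equals $-K(\gamma_i\ck,\gamma_j)$ for $i<j$, equals $0$ for $i=j$, and equals $K(\gamma_i\ck,\gamma_j)$ for $i>j$. The \emph{mutation} of the frame at $k$ consists of the roots
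\begin{equation}\label{mut}
\gamma_k'=-\gamma_k,\qquad\gamma_j'=\gamma_j+[\epsilon_kb_{kj}]_+\gamma_k\quad(j\ne k).
\end{equation}
The frame conditions show that $\epsilon_kb_{kj}>0$ forces $K(\gamma_k\ck,\gamma_j)<0$. So $\gamma_j'=t_k\gamma_j$ if $\epsilon_kb_{kj}>0$, and $\gamma_j'=\gamma_j$ otherwise. By Lemma~\ref{dihedral}, which case occurs does not depend on $A$.

\begin{prop}\label{mutation}
The roots $\gamma_j'$ can be ordered to form a frame.
\end{prop}
\begin{proof}
In the standard unfolding, mutate the set of lifts of the frame successively at all the lifts of $\gamma_k$. The form $\tilde\omega$ vanishes among the latter. So a lift $g$ of $\gamma_j$, for $j\ne k$, becomes $g+\sum_h[\epsilon_k\tilde\omega(h,g)]_+h$, summed over the lifts $h$ of $\gamma_k$. By Lemma~\ref{uniform}, this is $\tilde t_kg$ if $\epsilon_kb_{kj}>0$, and $g$ otherwise. Thus we obtain the set of all lifts of the $\gamma_j'$. By Theorem~\ref{ST}, this set has an exceptional ordering that satisfies (a), and we may put its positive vectors first.

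Number the $\gamma_j'$ in the order of their first lifts. If $i<j$ and $g$ is the first lift of $\gamma_i'$, then $\br{h,g}=0$ for every lift $h$ of $\gamma_j'$. So $E(\gamma_j',\gamma_i')=0$ by \eqref{adjoint} and \eqref{sum}. The same summation gives $K(\gamma_i',\gamma_j')\le0$ for distinct roots of equal sign. Finally, whenever $E$ is upper unitriangular on a basis of roots, the product $z$ of their reflections satisfies $E(y,zx)=-E(x,y)$ for all $x,y$ \cite{Ho}. This identity determines $z$, so the product of the reflections of the $\gamma_j'$ is $c$.
\end{proof}

\section{Proof of the combinatorial isomorphism}\label{proof sec}
In this section $A$ is arbitrary, and we prove Theorem~\ref{main} in three steps.

\begin{prop}\label{fan}
The coroots of the compatible sets span a simplicial fan in $V\ck$, and the roots span a simplicial fan in $V$. A piecewise linear homeomorphism $\nu_c:V\ck\to V^*$ takes the cone spanned by the coroots of $\bcl_c(u)$ to $\bCone_c(u)$.
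\end{prop}
\begin{proof}
We show that a vector $y\in V\ck$ has at most one expression as a positive combination of the coroots of a compatible set. If $-\alpha_j\ck$ occurs in an expression, then no other term involves $\alpha_j\ck$. So the negative coordinates of $y$ determine the negative terms, and we may assume that $y=\sum x_t\beta_t\ck$ with $x_t>0$. In any unfolding of $A$, the weights $\mu(X)=x_tw_X$ for $X\in\X(t)$ form a rigid weighting, by Lemmas~\ref{blocks} and~\ref{uniform}. Its dimension vector is $\sigma y$. So Lemma~\ref{unique} determines the $t$ and the $x_t$. The statement about roots is the statement about coroots for the transpose of $A$.

For $y=\sum y_i\alpha_i\ck$, define as in the integral case (compare \cite{RSt})
\[\nu_c(y)(\alpha_j)=-y_j-\sum_{i<j}a_{ij}[y_i]_+.\]
This triangular map is a homeomorphism. It is linear on each orthant, and hence on each cone of the fan. It sends a positive coroot $\beta\ck$ to $-E(\beta\ck,\cdot)$. It sends $-\alpha_j\ck$ to the $j$th coordinate functional, which is $E(\pi_j\ck,\cdot)$ by Lemma~\ref{dual}. So, again by Lemma~\ref{dual}, it sends the coroots of $\bcl_c(u)$ to the basis dual to the frame of $u$.
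\end{proof}

With Proposition~\ref{clusters}, this proves part (ii) of Theorem~\ref{main}. The next proposition completes part (i).

\begin{prop}\label{connected}
Every compatible set of $n-1$ roots lies in exactly two clusters, and their frames are related by mutation. The exchange graph is connected.
\end{prop}
\begin{proof}
Mutation at $k$ changes only the $k$th vector of the dual basis, so it gives a second maximal cone on the corresponding facet. A fan cannot have a third.

For connectivity, we use induction on $n$ and may assume $n\ge2$. Fix an almost positive $c$-root. Let $\lambda$ be the root that corresponds to it in Lemma~\ref{dual}, and let $x=ct_\lambda$. If a frame has $\lambda_k=\lambda$, then deleting $\gamma_k$ leaves a frame for $(W_x,x)$. This smaller frame determines the larger one, since two maximal cones that contain a common ray and have the same walls through it overlap. Mutation at $j\ne k$ preserves $\lambda$ and induces a mutation of the smaller frame. So, by induction, the clusters containing the fixed root form a connected subgraph.

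It now suffices to link every positive root $\beta_t$, $t\le c$, to a negative simple root by a chain of compatible pairs. A simple root $\alpha_i$ is compatible with $-\alpha_j$ for $j\ne i$. If $t$ is not simple, it has a short cover $x$ by Lemma~\ref{short}. Hurwitz moves in $W_x$ link $t$, through noncanonical and hence compatible pairs, to a canonical generator $r$ of $W_x$. Since $|r|<|t|$, we finish by induction on size.
\end{proof}

We turn to sortable elements, and write $v\succeq s$ when $\ell(sv)<\ell(v)$. Let $s=s_1$, and let $v$ be $c$-sortable. If $v\not\succeq s$, then $v$ is an $sc$-sortable element of the subgroup generated by $S\setminus\{s\}$. If $v\succeq s$, then $sv$ is $scs$-sortable. The Cambrian cone is $\Cone_c(v)=\{\theta:\theta(\gamma)\ge0\text{ for }\gamma\in C_c(v)\}$, where \cite[Section~5]{RS2}
\[C_c(v)=\begin{cases}\{\alpha_1\}\cup C_{sc}(v)&\text{if }v\not\succeq s,\\ s\,C_{scs}(sv)&\text{if }v\succeq s.\end{cases}\]
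In the same two cases, $\cl_c(v)$ equals $\{-\alpha_1\}\cup\cl_{sc}(v)$ and $\sigma_s\cl_{scs}(sv)$. Here $\sigma_s$ fixes $-\alpha_j$ for $j\ne1$ and otherwise acts as $s$. This is \cite[Lemma~5.5]{RS1}. It is immediate from the definition of $\cl_c$ by sorting words, and does not need finiteness. The positive roots in $\cl_c(v)$ belong to inversions of $v$.

Let $D$ be the dominant chamber. By \cite[Theorem~6.3]{RS2}, each chamber $wD$ lies in exactly one Cambrian cone, and $vD\subseteq\Cone_c(v)$. This concerns only the signs of roots on chambers, so it holds for every $A$.

\begin{prop}\label{sortable}
For each $c$-sortable $v$, the set $C_c(v)$ is the frame of some $u\le c$, and $\cl_c(v)=\bcl_c(u)$.
\end{prop}
\begin{proof}
We use induction on rank and length, computing $\bcl_c$ by Lemma~\ref{dual}. If $v\not\succeq s$, place $\alpha_1$ in front of the $sc$-frame $C_{sc}(v)$. The result is a $c$-frame with $\lambda_1=-\pi_1$, and the other $\lambda_i$ are unchanged.

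If $v\succeq s$, let $(\gamma_i)$ be the $scs$-frame $C_{scs}(sv)$. It does not contain $-\alpha_1$, since its cone contains $svD$. If it does not contain $\alpha_1$ either, then $s$ preserves all signs and $(s\gamma_i)$ is a $c$-frame. Suppose that $\gamma_k=\alpha_1$. Since $s$ is last in $scs$, equation \eqref{triangular} shows that for $j>k$ the number $K(\alpha_1\ck,\gamma_j)$ is the coefficient of $\alpha_1$ in $\gamma_j$. For positive $\gamma_j$ it is therefore zero, by the frame condition. So we may assume that $\gamma_k$ is the last positive root. For negative $\gamma_j$ it is nonpositive. So $(s\gamma_i)$ is again a $c$-frame.

The new frame has roots $s\lambda_i$ in place of $\lambda_i$. The roots that play the part of the $\pi_j$ for $scs$ are $\alpha_1$ for $j=1$ and $s\pi_j$ for $j\ne1$. No $\lambda_i$ equals $\alpha_1$, because $s$ is not an inversion of $sv$. So applying $s$ to the $\lambda_i$ amounts to applying $\sigma_s$ to the cluster.
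\end{proof}

Thus the Cambrian cones are maximal cones of $\bF_c$, and they meet the interior of the Tits cone. Conversely, a maximal cone that meets the interior of the Tits cone shares an interior point with some chamber $wD$, and hence with a Cambrian cone. Since $\bF_c$ is a fan, the two cones are equal. This completes the proof of Theorem~\ref{main}.

\begin{remark}
If $W$ is finite, the Tits cone is all of $V^*$, so our clusters are the sets $\cl_c(v)$. By \cite[Theorem~5.2]{RS1} these are the usual $c$-clusters. If $W$ is infinite, then $\bCone_c(c)=-D$ is not a Cambrian cone. So sortable elements suffice exactly when $W$ is finite.
\end{remark}

\section{Connections to cluster algebras}\label{alg sec}
In this section we prove Theorem~\ref{sign}. The $C$-matrices of a real matrix $B$ are the lower halves of the matrices obtained from $\binom{B}{I}$ by matrix mutation. Their columns are the \emph{$\mathbf c$-vectors}. A vector is \emph{sign-coherent} if it does not have entries of both signs.

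\begin{proof}[Proof of Theorem~\ref{sign}]
If we mutate only at $i$ and $j$, the corresponding entries of the $C$-matrix evolve as they do for the $2\times2$ principal submatrix of $B$. So necessity follows from the classification in rank two \cite[Theorem~7.1]{AC}.

Conversely, the hypothesis says that the numbers $a_{ii}=2$ and $a_{ij}=-|b_{ij}|$ form a Cartan matrix for a Coxeter group. With $c=s_1\cdots s_n$, we have $b_{ij}=\omega(\alpha_i\ck,\alpha_j)$. We show by induction that, after any sequence of mutations, the $\mathbf c$-vectors are the roots $\gamma_i$ of a frame, in some order, and the exchange matrix is $\bigl(\omega(\gamma_i\ck,\gamma_j)\bigr)$.

Write $b_{ij}$ now for the entries of the current exchange matrix. Since $\gamma_k$ is sign-coherent, mutation at $k$ changes the $\mathbf c$-vectors by \eqref{mut}. By Proposition~\ref{mutation}, the result is a frame. The numbers $b_{ik}$ and $b_{ki}$ have opposite signs by Lemma~\ref{uniform}, so the new coroots are $-\gamma_k\ck$ and $\gamma_i\ck+[-\epsilon_kb_{ik}]_+\gamma_k\ck$. Hence the new values of $\omega$ are $-b_{ij}$ if $k\in\{i,j\}$, and otherwise
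\[b_{ij}+[-\epsilon_kb_{ik}]_+b_{kj}+b_{ik}[\epsilon_kb_{kj}]_+=b_{ij}+\operatorname{sgn}(b_{ik})[b_{ik}b_{kj}]_+.\]
This is matrix mutation, which completes the induction. So all $\mathbf c$-vectors are roots, and are sign-coherent. By Proposition~\ref{connected} every frame occurs, so the dual cones are exactly the maximal cones of $\bF_c$.
\end{proof}

For skew-symmetric $B$, sign-coherence implies that the $\mathbf g$-vectors of a seed are dual to its $\mathbf c$-vectors \cite[Proposition~4.8]{AC}. So $\bF_c$ is then the $\mathbf g$-vector fan of $B$.

\begin{remark}
Acyclicity cannot be dropped from Theorem~\ref{sign}: the oriented triangle with weights $1,1,\sqrt2$ is not sign-coherent \cite[Section~3]{AY}. Akagi and Yurikusa conjecture that sign-coherence holds whenever the condition on weights holds throughout the mutation class. We do not prove this for initial matrices with oriented cycles.
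\end{remark}

\section{Dual Artin groups}\label{artin sec}
In this section we prove Theorem~\ref{artin}, using the standard Cartan matrix. Let $G$ be the Artin group of $W$, with generators $b_s$ for $s\in S$. The dual Artin group $G_c\ck$ has a generator $[t]$ for each reflection $t\le c$, and its relations equate all factorizations of $c$. By Hurwitz transitivity, it suffices to impose the \emph{dual relations}
\[[t][t']=[tt't][t]\qquad(t\ne t',\ tt'\le c).\]
The natural map $G\to G_c\ck$ sends $b_s$ to $[s]$, and it is surjective for the same reason. It is an isomorphism in rank two, by direct calculation, and in rank three, by the theorem of Delucchi, Paolini and Salvetti \cite[Main Theorem~1(iv)]{DPS}.

\begin{proof}[Proof of Theorem~\ref{artin}]
For $x\le c$, let $h(x)$ be the sum of the sizes of the letters of its simple factorization. Suppose that $x$ has rank two and simple factorization $rr'$, and that $x$ is a short cover of a reflection $t$. Then $|t|\ge h(x)=|r|+|r'|$ by Lemma~\ref{size}. Fix a word $\Omega_{x,t}$ such that $[t]=\Omega_{x,t}([r],[r'])$ in the dual Artin group of $(W_x,x)$.

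We define $b_t\in G$ for all reflections $t\le c$ by induction on size. If $t\notin S$, choose a short cover $x_t$ by Lemma~\ref{short}(i), and put $b_t=\Omega_{x_t,t}(b_r,b_{r'})$, where $rr'$ is the simple factorization of $x_t$. Consider the following statements, for $x=rr'\le c$ of rank two and for each $t$ of which $x$ is a short cover.
\begin{enumerate}
\item[$B(x)$:] The elements $b_r$ and $b_{r'}$ satisfy the braid relation of $W_x$, if there is one.
\item[$F(x,t)$:] $b_t=\Omega_{x,t}(b_r,b_{r'})$.
\end{enumerate}
By the rank two case, these statements imply that the $b_t$ satisfy all the dual relations. Then $[t]\mapsto b_t$ is a left inverse of the natural surjection, and the theorem follows. Give $B(x)$ the level $h(x)$ and $F(x,t)$ the level $|t|$. We assume all statements of level less than $N$ and prove those of level $N$.

\emph{Claim. Let $y\le c$ have rank three, with $h(y)\le N$. Then there are elements $b_t^y\in G$, for reflections $t\le y$, that satisfy the dual relations of $(W_y,y)$ and have $b_t^y=b_t$ whenever $|t|<N$.}

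Let $r_1r_2r_3$ be the simple factorization of $y$. The statements $B(r_ir_j)$ for $i<j$ have level less than $N$. So there is a homomorphism from the Artin group of $W_y$ to $G$ that sends the generators to the $b_{r_i}$. By the rank three case, its domain is the dual Artin group of $(W_y,y)$. Let $b^y_t$ be the image of $[t]$. We check that $b^y_t=b_t$ for $|t|<N$ by induction on size. This is clear for $t=r_i$. Any other $t\le y$ has a short cover $x=rr'\le y$, by Lemma~\ref{short}(i) applied to $W_y$. Then
\[b_t^y=\Omega_{x,t}(b_r^y,b_{r'}^y)=\Omega_{x,t}(b_r,b_{r'})=b_t,\]
where the last equality is $F(x,t)$, of level less than $N$. This proves the claim.

Suppose that $B(x)$ has level $N$. If $x=c_I$, it is a defining relation of $G$. Otherwise $x$ has a short cover $y$. By Lemmas~\ref{short}(ii) and~\ref{size}, $h(y)\le h(x)=N$. The letters $r$ and $r'$ of $x$ have size less than $N$, so $b_r=b_r^y$ and $b_{r'}=b_{r'}^y$. The dual relations of $y$ include those of $x$, and these imply the braid relation.

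Suppose that $F(x,t)$ has level $N$. If $x=x_t$, it holds by definition. Otherwise Lemma~\ref{short}(iii) gives a common cover $y$ of $x$ and $x_t$ with $V_y=V_x+V_{x_t}$. The root $\beta_t$ is a strictly positive combination of the simple roots of $x$, and also of those of $x_t$. These roots are nonnegative combinations of the simple roots of $y$, and together they span $V_y$. So all three simple roots of $y$ have positive coefficient in $\beta_t$, and $h(y)\le|t|=N$ by Lemma~\ref{size}. The letters of the simple factorizations of $x$ and $x_t$ have size less than $N$. Therefore, by the claim, both sides of $F(x,t)$ equal $b_t^y$.
\end{proof}

\end{document}
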